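\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=cyan}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Gal}{\textnormal{Gal}}
\newcommand{\km}{\mathsf{k}}

\title[Pro-$p$ Galois groups that are not Bloch--Kato]{On the failure of the Bloch--Kato property for maximal pro-$p$ Galois groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be an odd prime and let $G_F(p)$ be the maximal pro-$p$ Galois group of a field $F$. If $F$ contains a primitive $p$-th root of unity, then the mod $p$ cohomology of each closed subgroup of $G_F(p)$ is generated in degree one, by the norm residue theorem.

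We show that the root of unity is needed: $G_{\Q(t)}(p)$ has an open subgroup whose second cohomology is not spanned by cup products. This subgroup still satisfies the formal version of Hilbert's Theorem 90 known as $1$-smoothness. Hence the Smoothness Conjecture of De Clercq and Florence is false for every odd $p$. It fails even for pro-$p$ groups all of whose closed subgroups have torsion-free abelianization.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Let $p$ be an odd prime and let $F$ be a field of characteristic different from $p$. The norm residue theorem of Merkurjev--Suslin \cite{MS} for $n=2$, and of Rost and Voevodsky \cite{Voe} in general, gives isomorphisms
\begin{equation}\label{eq:NR}
K_n^M(F)/p\cong H^n(F,\mu_p^{\otimes n}),\qquad n\geq 0.
\end{equation}
Write $F(p)$ for the compositum of the finite Galois extensions of $F$ of $p$-power degree, and put $G_F(p)=\Gal(F(p)/F)$. This paper concerns the restrictions that \eqref{eq:NR} places on the group $G_F(p)$.

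A pro-$p$ group is called \textbf{Bloch--Kato} if, for each closed subgroup $H$, the algebra $H^*(H,\Ff_p)$ is generated in degree one with relations in degree two \cite{BLMS,Q14}. It follows from \eqref{eq:NR} that $G_F(p)$ is Bloch--Kato when $\mu_p\subseteq F$, and this is one of the main tools for showing that a given group is not of this form. Much less is known when $\mu_p\not\subseteq F$. Min\'a\v{c} and Wadsworth \cite{MW} study the first two cohomology groups in that case by means of twisted coefficients, and twisted coefficients are also used in the recent work \cite{BFLQ}. We know of no earlier example of a field for which $G_F(p)$ is shown not to be Bloch--Kato.

A related problem is to find a group theoretic reason for \eqref{eq:NR}. Let $G$ be a pro-$p$ group, let $\theta\colon G\to 1+p\Z_p$ be a continuous character, and let $\Z/p^r(\theta^n)$ denote $\Z/p^r\Z$ with $G$ acting through $\theta^n$. Consider the reduction maps
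\begin{equation}\label{eq:lift}
H^n(H,\Z/p^r(\theta^n))\to H^n(H,\Ff_p),\qquad H\leq G \mbox{ closed},\quad r\geq 1.
\end{equation}
The group $G$ is called \textbf{$1$-smooth} if for some $\theta$ all the maps \eqref{eq:lift} with $n=1$ are surjective. De Clercq and Florence \cite{DF} conjectured that the surjectivity in \eqref{eq:NR} is a formal consequence of this version of Hilbert's Theorem 90. For pro-$p$ groups, their \emph{Smoothness Conjecture} asserts that
\begin{equation}\label{eq:SC}
G \mbox{ is $1$-smooth}\quad\Longrightarrow\quad H^*(G,\Ff_p) \mbox{ is generated by } H^1(G,\Ff_p),
\end{equation}
see also \cite{Q22}. It has been proved for $p$-adic analytic groups \cite{Q22}, for right-angled Artin pro-$p$ groups \cite{SZ}, and for their oriented analogues \cite{BQW}.

Our main result shows that the Bloch--Kato property fails already for $\Q(t)$.

\begin{thm}\label{thm:main}
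Let $p$ be an odd prime and let $k$ be a number field in which some prime above $p$ ramifies in $k(\mu_p)/k$; for example, $k=\Q$. Then $G_{k(t)}(p)$ has an open subgroup $U$ for which the cup product
\[
H^1(U,\Ff_p)\otimes H^1(U,\Ff_p)\to H^2(U,\Ff_p)
\]
is not surjective. In particular, $G_{k(t)}(p)$ is not Bloch--Kato.
\end{thm}

Thus $G_{\Q(t)}(p)$ does not embed in the maximal pro-$p$ Galois group of any field containing a primitive $p$-th root of unity. On the other hand, $1$-smoothness does not depend on roots of unity (Proposition~\ref{prop:smooth}). So $U$ violates \eqref{eq:SC}.

\begin{cor}\label{cor:SC}
The Smoothness Conjecture is false for every odd prime $p$.
\end{cor}

One might try to repair \eqref{eq:SC} by assuming that \eqref{eq:lift} is surjective in all degrees, by assuming that $\theta$ is trivial, or by allowing corestrictions in the conclusion. None of these changes suffices.

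\begin{thm}\label{thm:more}
Let $p$ be an odd prime and let $m$ be a positive multiple of $p-1$. For each of the following properties there is a pair $(G,\theta)$ which has that property and for which the maps \eqref{eq:lift} are surjective for all $n\geq1$.
\begin{enumerate}
\item Some class in $H^2(G,\Ff_p)$ is not a sum of corestrictions, from open subgroups, of cup products of classes of degree one.
\item The character $\theta$ is trivial, every closed subgroup of $G$ has torsion-free abelianization, and $H^2(G,\Ff_p)$ is not spanned by cup products of classes of degree one.
\item Every product of $p+1$ classes of degree one is zero, but $H^m(G,\Ff_p)\neq0$.
\end{enumerate}
\end{thm}

The groups in (2) are the absolutely torsion-free groups of W\"urfel \cite{Wur}. Our method does not decide \eqref{eq:SC} for $p=2$ or for finitely generated $G$. It also does not tell whether one may take $U=G_{k(t)}(p)$ in Theorem~\ref{thm:main}.

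Let us describe the proof. It is easy to find classes in $H^2(F,\Ff_p)$ that are not sums of cup products. For instance, let $\Q(\mu_p)^+$ be the maximal real subfield of $\Q(\mu_p)$ and take the symbol $\{2,t\}$ over $F=\Q(\mu_p)^+((t))$. This class, however, survives in $F(p)$, which is unramified over $F$, and so it says nothing about $G_F(p)$. The difficulty is to find such a class that dies in $F(p)$.

We achieve this with valuations of residue characteristic $p$. We first recall how cyclic extensions of degree $p$ descend from $F(\mu_p)$ to $F$ (Section~\ref{classify}). Applied to units close to $1$, the descent formula shows that the completion of $F(p)$ is perfectoid when $F$ is henselian of rank one and of mixed characteristic. Hence $G_F(p)$ has the same cohomology as $F$ (Section~\ref{cohform}). If $F(\mu_p)/F$ is ramified, the classes of degree one are represented by principal units, and a logarithmic derivative detects a class outside the span of their products (Section~\ref{symbols}). Finally, we realize these local groups as decomposition groups in $G_{k(t)}(p)$ (Section~\ref{sec:proof}).

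\section{Classifying the Cyclic Extensions}\label{classify}

In this section $F$ is a field of characteristic different from $p$.

\subsection{Galois Cohomology Preliminaries}

For the standard facts that we use, see \cite{Serre,GS}. Throughout the paper we write
\[
K=F(\mu_p),\qquad \Delta=\Gal(K/F),\qquad d=|\Delta|,
\]
and we let $\omega\colon\Delta\to\Ff_p^*$ be the injective character giving the action on $\mu_p$. As $d$ divides $p-1$, every $\Ff_p[\Delta]$-module $M$ is the direct sum of its eigenspaces
\[
M^{(j)}=\{x\in M:\sigma x=\omega(\sigma)^jx \mbox{ for all }\sigma\in\Delta\},\qquad j\in\Z/d\Z,
\]
and the functor $M\mapsto M^{(j)}$ is exact.

Put $\km_n(K)=K_n^M(K)/p$. Restriction identifies $H^n(F,\Ff_p)$ with $H^n(K,\Ff_p)^\Delta$, and $H^n(K,\mu_p^{\otimes n})=H^n(K,\Ff_p)\otimes\mu_p^{\otimes n}$. So, after a choice of a generator of $\mu_p$, \eqref{eq:NR} gives an isomorphism of graded rings
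\begin{equation}\label{eq:eigen}
\bigoplus_n H^n(F,\Ff_p)\cong\bigoplus_n\km_n(K)^{(n)}.
\end{equation}

We call $F$ \textbf{$p$-closed} if $H^1(F,\Ff_p)=0$. The field $F(p)$ is always $p$-closed. Hence $L(p)=F(p)$ whenever $F\subseteq L\subseteq F(p)$, and the closed subgroups of $G_F(p)$ are the groups $G_L(p)$ for such $L$.

Let $\theta$ be the projection of the $p$-adic cyclotomic character of $F$ to the second factor of $\Z_p^*=\mu_{p-1}\times(1+p\Z_p)$. Its image is pro-$p$, so $\theta$ is a character of $G_F(p)$. Over $K$ it coincides with the cyclotomic character.

\begin{prop}\label{prop:smooth}
The group $G_F(p)$ and all of its closed subgroups are $1$-smooth with respect to $\theta$.
\end{prop}

\begin{proof}
Let $F\subseteq L\subseteq F(p)$, $L'=L(\mu_p)$, and $M_r=\Z/p^r(\theta)$. The absolute Galois group of $F(p)$ acts trivially on $M_r$ and has no nonzero continuous homomorphism to it. By inflation-restriction, and since $p\nmid[L':L]$,
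\[
H^1(G_L(p),M_r)=H^1(L,M_r)=H^1(L',M_r)^{\Gal(L'/L)}.
\]
Over $L'$ we have $M_r\cong\mu_{p^r}$, so $H^1(L',M_r)\to H^1(L',M_1)$ is surjective by Kummer theory. Taking invariants under a group of order prime to $p$ preserves this surjectivity.
\end{proof}

\subsection{Explicit Descent}

For $\sigma\in\Delta$ let $a_\sigma\in\{1,\dots,p-1\}$ represent $\omega(\sigma)^{-1}$. For $j\geq1$ and $x\in K^*$ define
\begin{equation}\label{eq:Pj}
P_j(x)=\prod_{\sigma\in\Delta}\sigma(x)^{a_\sigma^j}.
\end{equation}
The description of cyclic extensions by the products $P_1(x)$ goes back to Albert \cite{Albert}. See also \cite{Saltman,MW}, and \cite[\S2.3]{BSM} for an explicit treatment over $\Ff_q(X)$.

\begin{lem}\label{lem:descent}
The classes of the elements $P_j(x)$, $x\in K^*$, form the group $\km_1(K)^{(j)}$. In particular, $F$ is $p$-closed if and only if $P_1(x)\in K^{*p}$ for all $x\in K^*$.
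\end{lem}

\begin{proof}
On $\km_1(K)=K^*/K^{*p}$ the map $P_j$ is $\sum_\sigma\omega(\sigma)^{-j}\sigma$, which is $d$ times the projection to $\km_1(K)^{(j)}$. The second assertion follows from \eqref{eq:eigen}.
\end{proof}

From this we deduce a statement of Grunwald--Wang type, cf.\ \cite{Saltman}. From now on all valuations are nontrivial and real-valued.

\begin{cor}\label{cor:decomp}
Let $F_0$ be a valued field of characteristic zero and let $F$ be its henselization. Then $G_F(p)$ is isomorphic to a closed subgroup of $G_{F_0}(p)$.
\end{cor}

\begin{proof}
Put $E=F_0(p)$. The compositum $E^h=EF$ is a henselization of $E$, and it is a Galois pro-$p$ extension of $F$. Since $\Gal(E^h/F)$ embeds in $\Gal(E/F_0)$, it suffices to show that $E^h$ is $p$-closed.

Let $w$ be the valuation of $E(\mu_p)$ induced from $E^h(\mu_p)$. Its stabilizer in $\Gal(E(\mu_p)/E)$ is $\Delta_w=\Gal(E^h(\mu_p)/E^h)$. Let $x\in E^h(\mu_p)^*$. The field $E(\mu_p)$ is dense in $E^h(\mu_p)$, so by weak approximation there is $y\in E(\mu_p)^*$ which is as close as we please to $x$ at $w$, and to $1$ at the other conjugates of $w$ over $E$. The $p$-th powers are open in $E^h(\mu_p)^*$. Hence, modulo $p$-th powers in this field, $\sigma(y)$ equals $\sigma(x)$ for $\sigma\in\Delta_w$ and equals $1$ for $\sigma\notin\Delta_w$.

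Thus $P_1(x)$, formed over $E^h$, has the same class as $P_1(y)$, formed over $E$. The latter is a $p$-th power because $E$ is $p$-closed. By Lemma~\ref{lem:descent}, $E^h$ is $p$-closed.
\end{proof}

\section{Cohomology Formula}\label{cohform}

In this section $(F,v)$ is a henselian valued field of characteristic zero and residue characteristic $p$. We also write $v$ for its unique extension to an algebraic closure, and $\Oo_L$ for the valuation ring of an algebraic extension $L$. Our aim is to compare the cohomology of $G_F(p)$ with that of $F$.

\begin{lem}\label{lem:frob}
Let $E=F(p)$. Then $v(E^*)$ is dense in $\mathbb{R}$, and the $p$-th power map on $\Oo_E/p\Oo_E$ is surjective.
\end{lem}

\begin{proof}
The field $E$ contains the cyclotomic $\Z_p$-extension of $\Q$, in which $p$ is totally ramified. So $v(E^*)$ contains $v(p)/p^n$ for all $n$, and is dense.

We use the notation of Section~\ref{classify} for the extension $E'=E(\mu_p)$ of $E$. By Hensel's lemma, $\omega$ lifts to a character $\tilde\omega\colon\Delta\to\mu_{p-1}\subseteq\Oo_E^*$ with $a_\sigma\tilde\omega(\sigma)\equiv1\bmod p$. By Hilbert's Theorem 90 there is $\lambda\in E'^*$ with $\sigma(\lambda)=\tilde\omega(\sigma)\lambda$ for all $\sigma\in\Delta$. After multiplying $\lambda$ by an element of $E^*$ we may assume that
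\[
0<2v(\lambda)\leq v(p).
\]

Let $b\in\Oo_E$. In $\Oo_{E'}$ we have
\[
P_1(1+\lambda b)=\prod_{\sigma\in\Delta}\bigl(1+\tilde\omega(\sigma)\lambda b\bigr)^{a_\sigma}\equiv1+d\lambda b \mod \lambda^2.
\]
As $E$ is $p$-closed, Lemma~\ref{lem:descent} shows that the left hand side equals $(1+z_b)^p$ for some $z_b\in\Oo_{E'}$. Since $\lambda^2$ divides $p$, we get
\begin{equation}\label{eq:zb}
z_b^p\equiv d\lambda b\mod\lambda^2.
\end{equation}
In particular $v(z_b^p)\geq v(\lambda)=v(z_1^p)$. So $\beta=z_b/z_1$ lies in $\Oo_{E'}$, and \eqref{eq:zb} gives $\beta^p\equiv b\bmod\lambda$. The ideal $\lambda\Oo_{E'}$ is $\Delta$-stable and contains $p$. Therefore $\gamma=d^{-1}\sum_\sigma\sigma(\beta)\in\Oo_E$ satisfies
\[
\gamma^p\equiv d^{-1}\sum_{\sigma\in\Delta}\sigma(\beta^p)\equiv b\mod\lambda.
\]

Now choose $\rho\in E$ with $0<pv(\rho)\leq v(\lambda)$. We have shown that each $b\in\Oo_E$ has the form $\gamma^p+\rho^pb'$ with $\gamma,b'\in\Oo_E$. Repeating this $n$ times, where $npv(\rho)\geq v(p)$, we find $\gamma_0,\dots,\gamma_{n-1}\in\Oo_E$ such that
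\[
b\equiv\sum_{i=0}^{n-1}\rho^{pi}\gamma_i^p\equiv\Big(\sum_{i=0}^{n-1}\rho^i\gamma_i\Big)^p\mod p.\qedhere
\]
\end{proof}

Recall that a complete valued field of residue characteristic $p$ is \textbf{perfectoid} if its valuation is not discrete and the $p$-th power map on $\Oo/p\Oo$ is surjective. The only fact we need is the tilting theorem \cite[Theorem~3.7]{Scholze}: the absolute Galois group of a perfectoid field is isomorphic to that of a field of characteristic $p$.

\begin{prop}\label{prop:inflation}
For every finite discrete $G_F(p)$-module $M$ of $p$-power order and every $n\geq0$, inflation is an isomorphism
\[
H^n(G_F(p),M)\cong H^n(F,M).
\]
In particular, there is an isomorphism of graded rings
\begin{equation}\label{eq:formula}
H^*(G_F(p),\Ff_p)\cong\bigoplus_n\km_n(K)^{(n)}.
\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:frob}, the completion of $E=F(p)$ is perfectoid. Since $E$ is henselian, it has the same absolute Galois group as its completion, by Krasner's lemma. A field of characteristic $p$ has $p$-cohomological dimension at most one \cite[II.2.2]{Serre}. So $H^j(E,M)=0$ for $j\geq2$. Also $H^1(E,M)=0$, since $E$ is $p$-closed and its absolute Galois group acts trivially on $M$. The Hochschild--Serre spectral sequence of $E/F$ now gives the first assertion, and \eqref{eq:formula} follows from \eqref{eq:eigen}.
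\end{proof}

\begin{cor}\label{cor:alllift}
For the pair $(G_F(p),\theta)$, the maps \eqref{eq:lift} are surjective for all $n\geq1$.
\end{cor}

\begin{proof}
Let $F\subseteq L\subseteq F(p)$, $L'=L(\mu_p)$, and $M_r=\Z/p^r(\theta^n)$. Proposition~\ref{prop:inflation} applies to $L$, so
\[
H^n(G_L(p),M_r)=H^n(L',M_r)^{\Gal(L'/L)}.
\]
Over $L'$ we have $M_r\cong\mu_{p^r}^{\otimes n}$. By \eqref{eq:NR}, the group $H^n(L',M_1)$ is spanned by symbols, and these lift to $H^n(L',M_r)$. We conclude as in Proposition~\ref{prop:smooth}.
\end{proof}

\section{An Indecomposable Class}\label{symbols}

We keep the assumptions of Section~\ref{cohform} and suppose in addition that $v$ is discrete. Let $\pi$ be a uniformizer of $K$, let $\kappa$ be the residue field of $K$, and put $U^i=1+\pi^i\Oo_K$ for $i\geq1$. A class of degree two is \textbf{decomposable} if it is a sum of products of classes of degree one.

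The graded pieces of the filtration that the $U^i$ induce on $\km_n(K)$ were described in terms of differential forms by Bloch and Kato \cite[\S\S4--5]{BK}. For base fields without $\mu_p$, see also Miki \cite{Miki} and Kurihara \cite{Kurihara}. We need only a small part of this theory, which we prove directly.

\subsection{Classes of Degree One}

Suppose that $K/F$ is totally ramified. It is tamely ramified, so
\[
\eta(\sigma)=\sigma(\pi)/\pi \bmod \pi
\]
defines an injective character $\eta\colon\Delta\to\Ff_p^*\subseteq\kappa^*$, independent of the choice of $\pi$.

\begin{defn}
We call $F$ \textbf{admissible} if $K/F$ is totally ramified of degree $d\geq2$ and $\eta=\omega^{-1}$.
\end{defn}

If $K/F$ is a ramified quadratic extension, then $F$ is automatically admissible.

\begin{lem}\label{lem:level}
Suppose that $K/F$ is totally ramified of degree $d\geq2$. Then every class in $\km_1(K)^{(1)}$ has a representative in $U^1$. If $F$ is admissible, it has a representative in $U^{d-1}$.
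\end{lem}

\begin{proof}
The group $\Delta$ acts trivially on $K^*/\Oo_K^*$ and on $\Oo_K^*/U^1=\kappa^*$, and it acts through $\eta^i$ on $U^i/U^{i+1}$. Hence the only characters that can occur in $K^*/U^rK^{*p}$ are $\eta^i$ with $0\leq i<r$. For $r=1$ this excludes $\omega$, because $\omega\neq1$. If $\eta=\omega^{-1}$, it excludes $\omega$ for $r=d-1$ as well. In both cases $\km_1(K)^{(1)}$ has trivial image in $K^*/U^rK^{*p}$.
\end{proof}

\subsection{Logarithmic Derivatives}

Fix $1\leq r\leq p-1$, put $R=\Oo_K/\pi^r\Oo_K$, and denote reduction to $R$ by a bar. Since $\mu_p\subseteq K$, the element $\pi^{p-1}$ divides $p$, so $R$ has characteristic $p$.

Suppose that we are given derivations $\delta_1,\delta_2$ of $R$ and elements $c_1,c_2\in R$ with $\delta_i(\bar\pi)=c_i\bar\pi$. Define homomorphisms $D_i\colon K^*\to R$ by
\[
D_i(u\pi^n)=\delta_i(\bar u)/\bar u+nc_i,\qquad u\in\Oo_K^*,\ n\in\Z.
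\]
They vanish on $U^r$, on $K^{*p}$, and on $-1$. By the Leibniz rule,
\begin{equation}\label{eq:logder}
\delta_i(\bar x)=\bar xD_i(x),\qquad 0\neq x\in\Oo_K.
\end{equation}

\begin{lem}\label{lem:Psi}
There is a homomorphism $\Psi\colon\km_2(K)\to R$ with
\[
\Psi\{x,y\}=D_1(x)D_2(y)-D_2(x)D_1(y).
\]
It vanishes on all symbols $\{x,y\}$ with $x\in U^r$.
\end{lem}

\begin{proof}
Denote the right hand side by $B(x,y)$. It is bimultiplicative, alternating, killed by $p$, and zero for $x\in U^r$. So we need only check that $B(x,1-x)=0$ for $x\neq0,1$.

Suppose that $x\in\Oo_K$. One of $x$ and $1-x$ is a unit, and by symmetry we may assume that $1-x$ is. By \eqref{eq:logder},
\[
D_i(1-x)=-\frac{\bar x}{1-\bar x}D_i(x),\qquad i=1,2,
\]
so $B(x,1-x)=0$. If $x\notin\Oo_K$, we write $1-x=-x(1-x^{-1})$ and obtain $B(x,1-x)=-B(x^{-1},1-x^{-1})=0$.
\end{proof}

\subsection{Constructing the Class}

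\begin{prop}\label{prop:local}
Suppose that $F$ is admissible and that $\kappa$ is not perfect. Then $H^2(G_F(p),\Ff_p)$ contains a class which is not decomposable.
\end{prop}

\begin{proof}
The residue field of $F$ is also $\kappa$. Choose $T\in\Oo_F^*$ whose residue $\tau$ is not in $\kappa^p$, and a derivation $\partial$ of $\kappa$ with $\partial\tau=\tau$.

Take $r=d-1$. By Cohen's structure theorem, $R\cong\kappa[X]/(X^{d-1})$ with $X=\bar\pi$. Let $\delta_1=X\,\frac{d}{dX}$ and $c_1=1$. Let $\delta_2$ act by $\partial$ on the coefficients, and put $c_2=0$. Then
\begin{equation}\label{eq:DT}
D_1(T)\equiv0,\qquad D_2(T)\equiv1\mod X.
\end{equation}
By \eqref{eq:formula} we may identify $H^2(G_F(p),\Ff_p)$ with $\km_2(K)^{(2)}$. By Lemmas~\ref{lem:level} and~\ref{lem:Psi}, the map $\Psi$ vanishes on the decomposable classes. As $\Delta$ fixes $T$, it suffices to find $x\in K^*$ whose class lies in $\km_1(K)^{(2)}$ and for which $\Psi\{x,T\}\neq0$.

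If $d=2$, then $\omega^2=1$ and $R=\kappa$. Let $x$ be a uniformizer of $F$. Then $D_1(x)=2$, and $\Psi\{x,T\}=2\neq0$ by \eqref{eq:DT}.

If $d>2$, let $x=P_2(1+\pi^{d-2})$. Its class lies in $\km_1(K)^{(2)}$ by Lemma~\ref{lem:descent}. Since $\eta^{d-2}=\omega^2$, we have
\[
x\equiv1+\sum_{\sigma\in\Delta}a_\sigma^2\,\omega(\sigma)^2\pi^{d-2}\equiv1+d\pi^{d-2}\mod\pi^{d-1}.
\]
Hence $D_1(x)=d(d-2)X^{d-2}$ and $D_2(x)=0$. By \eqref{eq:DT},
\[
\Psi\{x,T\}=d(d-2)X^{d-2},
\]
and this is nonzero because $2<d<p$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to find a valuation of $k(t)$ to which Proposition~\ref{prop:local} applies. Fix a valuation $v$ of $\overline{\Q}$ above a prime of $k$ that divides $p$ and ramifies in $k(\mu_p)$. Let $k^h\subseteq\overline{\Q}$ be the henselization of $k$.

\begin{lem}\label{lem:constants}
There is an admissible finite extension $k'$ of $k^h$.
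\end{lem}

\begin{proof}
Let $k_1$ be the maximal unramified subextension of $k^h(\mu_p)/k^h$. Then $k_1(\mu_p)/k_1$ is totally ramified of some degree $d\geq2$. Its characters $\omega$ and $\eta$ are injective, so $\omega=\eta^c$ with $\gcd(c,d)=1$. Choose $e\geq1$ with $ce\equiv-1\bmod d$, and obtain $k'$ by adjoining to $k_1$ an $e$-th root of a uniformizer.

Since $\gcd(e,d)=1$, the extension $k'(\mu_p)/k_1$ is totally ramified of degree $ed$. Hence $k'(\mu_p)/k'$ is totally ramified, with the same Galois group as $k_1(\mu_p)/k_1$; let $\eta'$ be its character. A uniformizer of $k_1(\mu_p)$ is a unit times the $e$-th power of a uniformizer of $k'(\mu_p)$. So $\eta=\eta'^{\,e}$, and $\omega=\eta'^{\,ce}=\eta'^{\,-1}$.
\end{proof}

Write $k'=k^h(\alpha)$. Choose an integer $N$ such that $Nv(p)>v(\alpha-\alpha')$ for all conjugates $\alpha'\neq\alpha$ of $\alpha$ over $k^h$, and put
\[
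T=(t-\alpha)/p^N.
\]
Extend $v$ to $\overline{\Q}(t)$ by the Gauss rule $v(\sum b_iT^i)=\min_i v(b_i)$, and then extend it to an algebraic closure. Let $F$ be the corresponding henselization of $k(t)$. It contains $k^h$.

If $\alpha'$ is a conjugate of $\alpha$ over $F$, then $v(t-\alpha')=v(t-\alpha)=Nv(p)$, because $F$ is henselian and contains $t$. So $v(\alpha-\alpha')\geq Nv(p)$, which forces $\alpha'=\alpha$. Thus $\alpha\in F$, and $F$ is the henselization of $k'(T)$ at the Gauss valuation.

It follows that $F$ has the same value group as $k'$, and that its residue field is a rational function field over a finite field. In particular, the residue field is not perfect. The extension $F(\mu_p)/F$ has degree at most $d$ and ramification index at least $d$. Hence it is totally ramified of degree $d$, and a uniformizer of $k'(\mu_p)$ is one of $F(\mu_p)$. So $F$ is admissible.

By Corollary~\ref{cor:decomp}, we may regard $D=G_F(p)$ as a closed subgroup of $G_{k(t)}(p)$. By Proposition~\ref{prop:local}, there is a class $\xi\in H^2(D,\Ff_p)$ which is not decomposable. Since
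\[
H^2(D,\Ff_p)=\varinjlim_{U}H^2(U,\Ff_p),
\]
where $U$ runs over the open subgroups containing $D$, the class $\xi$ is the restriction of some $\xi_U\in H^2(U,\Ff_p)$. Restriction preserves cup products, so $\xi_U$ is not decomposable. This proves Theorem~\ref{thm:main}. The group $U$ is $1$-smooth by Proposition~\ref{prop:smooth}, and Corollary~\ref{cor:SC} follows.
\qed

\section{Proof of Theorem~\ref{thm:more}}\label{sec:more}

In each case we take $G=G_F(p)$ for a field $F$ as in Section~\ref{cohform}. So the maps \eqref{eq:lift} are surjective by Corollary~\ref{cor:alllift}, and the cohomology of $G$ is given by \eqref{eq:formula}. Rational function fields over subfields of $\Q(\mu_{p^\infty})$ carry the Gauss extension of the unique $p$-adic valuation.

For (1), let $F$ be the henselization of $\Q(\mu_p)^+(t)$ and let $x$ be a uniformizer of $F$. Here $K/F$ is a ramified quadratic extension and $\kappa=\Ff_p(t)$. The tame symbol $\km_2(K)\to\kappa^*/\kappa^{*p}$ sends the class $\{x,t\}\in\km_2(K)^{(2)}$ to $t^{\pm2}\neq1$.

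An open subgroup of $G$ has the form $G_L(p)$ with $[L:F]$ a power of $p$. The extension $LK/L$ is again ramified quadratic. By Lemma~\ref{lem:level}, a decomposable class over $L$ is a sum of symbols of principal units of $LK$, and so it has trivial tame symbol. Since $L$ and $K$ are linearly disjoint over $F$, corestriction corresponds under \eqref{eq:formula} to the norm $\km_2(LK)\to\km_2(K)$. The tame symbol of a norm is the norm of the tame symbol; for these two compatibilities see \cite[Chapter~7]{GS}. Therefore every sum of corestrictions of decomposable classes has trivial tame symbol, and $\{x,t\}$ is not such a sum.

For (2), let $F_n$ be the henselization of $\Q(\mu_{p^n})^+(s,t)$, $n\geq1$, and let $F=\bigcup_nF_n$. The cyclotomic character of $F$ takes values in $\{\pm1\}$, so $\theta$ is trivial. Let $H$ be a closed subgroup of $G$. By \eqref{eq:lift} in degree one, every element of order $p$ in the torsion group $\mathrm{Hom}(H,\Q_p/\Z_p)$ is divisible by all powers of $p$. Hence this group is divisible, and its dual $H^{\mathrm{ab}}$ is torsion-free.

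Each $F_n(\mu_p)/F_n$ is a ramified quadratic extension with residue field $\Ff_p(s,t)$. So the symbol $\{s,t\}$ defines compatible classes in the groups $H^2(F_n,\Ff_p)$. Apply Lemma~\ref{lem:Psi} to $F_n$ with
\[
r=1,\qquad\delta_1=s\frac{\partial}{\partial s},\qquad\delta_2=t\frac{\partial}{\partial t},\qquad c_1=c_2=0.
\]
Then $\Psi\{s,t\}=1$, while $\Psi$ vanishes on the decomposable classes by Lemma~\ref{lem:level}. So $\{s,t\}$ is not decomposable over any $F_n$. Hence it is not decomposable in
\[
H^*(G,\Ff_p)=H^*(F,\Ff_p)=\varinjlim_nH^*(F_n,\Ff_p).
\]

For (3), let $F$ be the henselization of $\Q(t_1,\dots,t_m)$. Then $K/F$ is totally ramified of degree $p-1$, so $\{t_1,\dots,t_m\}\in\km_m(K)^{(m)}$. This symbol is nonzero: its specialization to $\kappa=\Ff_p(t_1,\dots,t_m)$ has the nonzero differential symbol $\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_m}{t_m}$. Thus $H^m(G,\Ff_p)\neq0$.

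Let $I^i$ be the ideal of $\bigoplus_n\km_n(K)$ generated by the classes of $U^i$. We recall from \cite[\S4]{BK} why $I^iI^j\subseteq I^{i+j}$. If $0\neq a\in\pi^i\Oo_K$ and $b\in\pi^j\Oo_K$, then $(1+a(1+b))/(1+a)\in U^{i+j}$. So, by the Steinberg relation,
\[
\begin{split}
\{1+a,1+b\}&\equiv\{1+a(1+b),1+b\}=-\{1+a(1+b),-a\}\\
&\equiv-\{1+a,-a\}=0\mod I^{i+j}.
\end{split}
\]
By Lemma~\ref{lem:level}, a product of $p+1$ classes of $H^1(G,\Ff_p)$ therefore lies in $I^{p+1}$. Finally, $p$ is a unit times $\pi^{p-1}$, so $U^{p+1}\subseteq K^{*p}$ by Hensel's lemma, and $I^{p+1}=0$.
\qed

\end{document}
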